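\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The one-phase problem under a convexity constraint]{Optimal regularity for the one-phase problem under a convexity constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a minimizer of the Bernoulli one-phase energy, or of a Dirichlet eigenvalue, among convex sets has a normal with modulus of continuity $1/|\log r|$. For the one-phase energy the power of the logarithm is sharp in $\R^3$, and $C^{1,\alpha}$ regularity fails in every dimension $n\ge3$. The singularities come from a Signorini-type problem whose obstacle is created by the constraint.
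\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^n$, $n\ge2$, be the closure of a bounded open set with $C^2$ boundary, and let $Q>0$ be a constant. The one-phase problem with a convexity constraint asks for a minimizer of
\[
J(\W)=\inf\Big\{\int_\W|Du|^2:\ u\in H^1_0(\W),\ u=1\text{ on }K\Big\}+Q^2|\W|
\]
among the bounded convex open sets $\W$ that contain the interior of $K$. We write $u$ for the function that attains the infimum. It is harmonic in $\W\setminus K$ and $0\le u\le 1$.

Without the constraint, $u$ satisfies the Bernoulli condition $|Du|=Q$ on $\p\W$, and flat free boundaries are smooth \cite{AC}. For convex $K$ the Bernoulli problem has a convex solution \cite{HS}. For general $K$ the constraint is active, and $\p\W$ can contain segments and flat pieces on which the Bernoulli condition is lost. The same happens when a Dirichlet eigenvalue $\lambda_k(\W)$ is minimized among convex sets of given volume \cite{HO}.

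How regular are such optimal convex sets? Bucur \cite{B} proved $C^1$ regularity for a class of functionals that includes the eigenvalues. For $\lambda_2$ in the plane, Lamboley \cite{L} obtained the sharp regularity $C^{1,1/2}$, assuming that the boundary contains finitely many segments. The exponent $1/2$ also appears, in every dimension, when a one-phase free boundary detaches from a smooth fixed boundary \cite{CS}. So $C^{1,1/2}$ is the natural guess. To our knowledge, no improvement of $C^1$ was known for $n\ge3$.

We show that the guess is wrong and that the correct modulus of continuity is logarithmic.

\begin{theorem}\label{thm:log}
Let $\W\subset\R^n$ be a minimizer of $J$ with $K\subset\W$, or a minimizer of $\lambda_k$ among convex sets of given volume. Then $\p\W$ is $C^1$, and there is a constant $C$ such that its normal satisfies
\[
|\nu(X)-\nu(Y)|\le \frac{C}{\big|\log|X-Y|\big|}\qquad\text{for }X,Y\in\p\W,\quad 0<|X-Y|\le 1/2.
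\]
\end{theorem}

The inclusion $K\subset\W$ is automatic when $n\le3$. To state the converse, we say that $K\subset\R^3$ has a \emph{nondegenerate tritangent plane} if some supporting plane touches $K$ at exactly three points, these points are not collinear, and $\p K$ has positive Gauss curvature at each of them. Three disjoint unit balls with non-collinear centers are an example. The condition is open under $C^2$ perturbations, and it also holds for suitable connected sets with analytic boundary.

\begin{theorem}\label{thm:sing}
Assume that $K\subset\R^3$ has a nondegenerate tritangent plane. There is $Q_0$ such that, for all $Q\ge Q_0$ and every minimizer $\W$ of $J$, the gradient $Du$ has no continuous extension to $\p\W$. In particular $\p\W$ is not $C^{1,\mathrm{Dini}}$.
\end{theorem}

Thus $\p\W$ is not $C^{1,\alpha}$ for any $\alpha>0$, and $|\log r|^{-1}$ cannot be replaced by $|\log r|^{-\gamma}$ with $\gamma>1$ in Theorem \ref{thm:log}. This happens with constant coefficients and for an open set of data. The failure persists in higher dimensions.

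\begin{theorem}\label{thm:high}
Let $n\ge3$ and let $K\subset\R^n$ be the union of three disjoint closed unit balls with non-collinear centers. For all large $Q$, the functional $J$ has a minimizer whose boundary is not $C^{1,\mathrm{Dini}}$.
\end{theorem}

We do not claim that Theorem \ref{thm:log} is sharp in the plane, or for the eigenvalue problem.

Our starting point is the idea of Chang-Lara and Savin \cite{CS}: a constrained one-phase free boundary inherits its regularity from a Signorini problem. Here is a formal version in our setting. Suppose that $\p\W$ is locally the graph of a function $g$ with small slope. Freeze the segments of $\p\W$ that leave the neighborhood, and let $\psi$ be the supremum of their tangent planes. Then $\psi$ is an obstacle for $g$. Near the ends of the segments we expect $|Du|\ge Q$, with equality where $g>\psi$. If $u\approx a(x_n-w)$, then $w\approx g$ on $\{x_n=0\}$ and $\log|Du|\approx\log a-\p_nw$. With $\kappa=\log(a/Q)$ we arrive at
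\begin{equation}\label{SP}
\begin{cases}
\Delta w=0&\text{in }\{x_n>0\},\\
w\ge\psi,\quad \p_nw\le\kappa&\text{on }\{x_n=0\},\\
\p_nw=\kappa&\text{on }\{x_n=0\}\cap\{w>\psi\}.
\end{cases}
\end{equation}

For smooth $\psi$ the solution is $C^{1,1/2}$ \cite{AtC}. However, $\psi$ has a crease where two families of segments meet. Take $\psi=\tau|x_1|$ with $\tau$ small, and $\kappa>0$. The solution leaves the obstacle on a strip $|x_1|<l$, where $\p_1w=\frac{2\tau}\pi\arcsin(x_1/l)$. At distance $r\gg l$ from the crease, $\p_nw\approx\kappa-\frac{2\tau}{\pi}\log(r/l)$. Since $\p_nw$ is small for $r\approx1$,
\[
\tau\approx\frac{\pi\kappa}{2|\log l|}.
\]
So the normal turns by about $1/|\log l|$ over a distance $l$. If the crease fades out at a point where $\kappa>0$, then arbitrarily small values of $l$ occur. In Theorem \ref{thm:sing} the minimizer has a nearly triangular flat face, and we expect this behavior at its corners. This computation is only motivation. The proofs work directly with the nonlinear problem.

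\subsection{Earlier work and plan of the paper}

When the energy contains the perimeter, optimal convex sets are $C^{1,1}$ under natural hypotheses. This is due to Lamboley, Novruzi and Pierre \cite{LNP} in the plane, and to Lamboley and Prunier \cite{LPr} in all dimensions. Without the perimeter, the closest results are those of \cite{B,HO,L} mentioned above. The survey \cite{LP} discusses the regularity of optimal spectral domains and its open problems.

Several of our tools have known ancestors. Cutting off a cap is the usual way to test convex minimizers \cite{B,LPr}, and we use it to obtain a version of the nondegeneracy estimate of Alt and Caffarelli \cite{AC}. The balance of forces in Lemma \ref{lem:balance} is analogous to the conditions of Rochet and Chon\'e \cite{RC} for convex functions and of Henrot and Oudet \cite{HO} on planar segments. We derive it by moving supporting planes, as in Jerison's work on Minkowski problems \cite{J}. The relation between the Dini condition and the Hopf lemma is classical in one direction \cite{W}. Its necessity in convex domains is due to Apushkinskaya and Nazarov \cite{AN}.

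Section \ref{sec:prelim} collects facts about convex graphs and harmonic functions. In Section \ref{sec:log} we prove Theorem \ref{thm:log} through a nonlinear form of the inequality $\p_nw\le\kappa$. In Section \ref{sec:sing} we prove Theorems \ref{thm:sing} and \ref{thm:high}. The main work there is to bound the obstacle formed by the long segments. We then use the complementarity in \eqref{SP} to compare the free boundary with a barrier.

\section{Preliminaries}\label{sec:prelim}

We write $X=(x,x_n)$ for points of $\R^n$, and $B_r$, $B'_r$ for balls in $\R^n$, $\R^{n-1}$. Functions in $H^1_0(\W)$ are extended by zero. We use two standard facts \cite{S}: a compact convex set is the convex hull of its extreme points, and every extreme point is a limit of exposed points.

\subsection{Existence}\label{ss:ex}

The sets in a minimizing sequence for $J$ contain a fixed ball and have bounded volume, so they are uniformly bounded. Blaschke's selection theorem and the lower semicontinuity of the Dirichlet integral give a minimizer.

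Suppose that $\p\W$ touches $K$. Then a ball contained in $K$ is tangent to a supporting plane of $\W$. In coordinates centered at the contact point, $u$ drops from $1$ to $0$ along vertical segments of length at most $C|x|^2$. Its energy is at least $c\int_{B'_r}|x|^{-2}dx$, which is infinite for $n\le3$. Hence $K\subset\W$ in these dimensions.

\subsection{Convex graphs}

Let $g$ be convex and let $P_x$ be a supporting affine function at $x$. The quantity
\[
\theta_x(r)=\frac1r\sup_{B'_r(x)}(g-P_x)
\]
is nondecreasing in $r$. Since $g-P_x$ is nonnegative and subharmonic,
\begin{equation}\label{eq:mean}
r\theta_x(r)\le C\fint_{\p B'_{2r}(x)}(g-P_x)=C\Big(\fint_{\p B'_{2r}(x)}g-g(x)\Big).
\end{equation}
If $g$ is $C^1$, convexity also gives
\begin{align}
g(\xi)=P_x(\xi)\quad&\Longrightarrow\quad\theta_{(1-t)x+t\xi}(r)\le\theta_x\big(r/(1-t)\big)\quad\text{for }0\le t<1,\label{eq:homothety}\\
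P_\xi(x)\ge g(x)-\eta\quad&\Longrightarrow\quad|Dg(\xi)-Dg(x)|\le\theta_x(r)+\eta/r.\label{eq:subgrad}
\end{align}
For \eqref{eq:homothety}, write $(1-t)x+t\xi+h=(1-t)(x+\frac h{1-t})+t\xi$. For \eqref{eq:subgrad}, use $g\ge P_\xi$ on $\p B'_r(x)$.

\subsection{A two-sided Hopf lemma}

We need the following quantitative form of the results in \cite{W,AN}.

\begin{lemma}\label{lem:hopf}
Let $g\in C^1(B'_2)$ be convex, with $g(0)=0$ and $|Dg|\le1/10$. Let $w$ be positive and harmonic in $B_1\cap\{x_n>g\}$. Assume that $w$ is $C^1$ up to the graph and vanishes on it. Then, with $\cD=\int_0^1\theta_0(r)\,dr/r$ and dimensional constants,
\[
ce^{-C\cD}\le\frac{|Dw(0)|}{w(e_n/2)}\le Ce^{-c\cD}.
\]
\end{lemma}

\begin{proof}
Extend $w$ by zero, so that $\mu=\Delta w$ is a nonnegative measure on the graph. Let $\zeta$ be the signed distance to the tangent plane at $0$, positive above it. By Green's formula,
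\[
H(r):=r^{-n-1}\int_{\p B_r}w\zeta\qquad\text{satisfies}\qquad H'(r)=r^{-n-1}\int_{B_r}\zeta\,d\mu,
\]
and $H(0^+)=c_n|Dw(0)|$. For $r\le1/8$ and any point $Y$ of the graph in $B_r$, the quantities
\[
\mu(B_{r/4}(Y)),\qquad\mu(B_r),\qquad r^{n-2}w(re_n),\qquad r^{n-1}H(r)
\]
are comparable. These are the standard Harnack, Carleson and harmonic measure estimates in Lipschitz domains \cite{CFMS}.

On the graph in $B_r$ we have $0\le\zeta\le r\theta_0(r)$. For a lower bound, let $\xi\in\p B'_{r/4}$ maximize $g-P_0$ over $\overline{B'_{r/4}}$. The gradient of $g-P_0$ at $\xi$ is a nonnegative multiple of $\xi$. By convexity, $g-P_0\ge\frac r4\theta_0(r/4)$ in $B'_{r/4}(2\xi)$. Taking $Y=(2\xi,g(2\xi))$, we obtain
\[
c\,\frac{\theta_0(r/4)}r\le\frac{H'(r)}{H(r)}\le C\,\frac{\theta_0(r)}r .
\]
Integrate over $(0,1/8)$, and use that $\theta_0\le1$ and that $H(1/8)$ is comparable to $w(e_n/2)$.
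\end{proof}

\section{Logarithmic regularity}\label{sec:log}

Throughout this section $\W$ is as in Theorem \ref{thm:log}, and constants may depend on $\W$ and on the data. Let $v\in H^1_0(\W)$ solve $-\Delta v=1$. Since $\W$ is convex, $v$ is Lipschitz and $\sqrt v$ is concave in $\W$ \cite{K}.

We let $f$ stand for $u$ in the one-phase problem, and for any of the first $k$ orthonormal eigenfunctions in the eigenvalue problem. The maximum principle gives $|f|\le Cv$. In the first case this uses $\min_Kv>0$, and in the second the boundedness of $f$.

\begin{lemma}\label{lem:nondeg}
There is $\eta>0$ such that $v\ge\eta\dist(\cdot,\p\W)$ at the points of $\W$ within distance $\eta$ of $\p\W$.
\end{lemma}

\begin{proof}
We first claim that, for $\eta$ small, every exposed point $X$ of $\overline\W$ satisfies
\begin{equation}\label{eq:nondeg}
\max_{\overline{B_s(X)}}v\ge\eta s\qquad\text{for }0<s\le\eta.
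\end{equation}
Suppose that this fails for some $s$. Barriers in the supporting half-balls at points of $\p\W\cap B_{s/2}(X)$ give $v\le C\eta\dist(\cdot,\p\W)$ in $\W\cap B_{s/4}(X)$. The same bound holds for $|f|$. By interior estimates, $|Df|\le C\eta$ in $\W\cap B_{s/8}(X)$.

Let $\zeta$ be the distance to a supporting plane that touches $\overline\W$ only at $X$. For small $h$ the cap $\W\cap\{\zeta<2h\}$ lies in $B_{s/8}(X)$. Set
\[
\W_h=\W\cap\{\zeta>h\},\qquad V=|\W\setminus\W_h|,\qquad\varphi=\min\{1,(\zeta-h)_+/h\}.
\]
By convexity the cap has volume at most $2^nV$. On it $|f|\le C\eta h$, so $|D(\varphi f)|\le C\eta$. Use the functions $\varphi f$ as test functions in $\W_h$. In the first problem we get
\[
J(\W_h)\le J(\W)+(C\eta^2-Q^2)V.
\]
In the second, the min-max formula gives $\lambda_k(\W_h)\le\lambda_k(\W)+C\eta^2V$, so the scale-invariant product $\lambda_k|\cdot|^{2/n}$ decreases if $\eta$ is small. Both contradict minimality, and \eqref{eq:nondeg} follows.

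By continuity \eqref{eq:nondeg} holds at all extreme points. The set $S=\{v\ge\eta s\}$ is compact and convex. The sum $S+\overline{B_s}$ contains the extreme points of $\overline\W$, so it contains $\overline\W$. If $Y\in\W$ has distance $s$ from $\p\W$, then $Y+\overline{B_s}\subset S+\overline{B_s}$. Comparing support functions gives $Y\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Let $\sigma$ be the surface measure on $\p\W$. We have $-\Delta v=\chi_\W-|Dv|\,\sigma$ in $\R^n$, where $Dv$ denotes the nontangential trace. By Lemma \ref{lem:nondeg}, $|Dv|\ge\eta$ almost everywhere on $\p\W$.

Fix a boundary point and a supporting plane there, say $0\in\p\W$ and $\W\subset\{x_n>0\}$. Let $\Gamma$ be the Green function of this half-space. Since $v(te_n)\ge0$,
\[
\eta\int_{\p\W}\Gamma(te_n,Y)\,d\sigma(Y)\le\int_\W\Gamma(te_n,Y)\,dY\le Ct.
\]
Divide by $t$ and apply Fatou's lemma. We obtain
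\[
\int_{\p\W}\frac{y_n}{|Y|^n}\,d\sigma(Y)\le C,
\]
with $C$ independent of the point and of the plane.

Now write $\p\W$ locally as the graph of a Lipschitz convex function $g$ over $B'_{4r_0}$. For $x\in B'_{r_0}$ and any supporting function $P_x$, the last estimate and \eqref{eq:mean} give
\[
\int_0^{r_0}\theta_x(r)\frac{dr}r\le C\int_{B'_{2r_0}(x)}\frac{g(\xi)-P_x(\xi)}{|\xi-x|^n}\,d\xi\le C.
\]
As $\theta_x$ is nondecreasing, $\theta_x(r)\le C/\log(r_0/r)$. Hence $g$ is differentiable. By convexity, $|Dg(\xi)-Dg(x)|\le2\theta_x(2|\xi-x|)$. A finite covering of $\p\W$ completes the proof.
\end{proof}

\section{Failure of Dini regularity}\label{sec:sing}

Let $K\subset\R^3$ have a nondegenerate tritangent plane, and let $\W$ be a minimizer. We know that $K\subset\W$ and that $\p\W$ is $C^1$. Arguing by contradiction, we assume that
\begin{equation}\label{H}\tag{H}
Du\text{ extends continuously to }\p\W.
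\end{equation}
This holds whenever $\p\W$ is $C^{1,\mathrm{Dini}}$, because a harmonic function that vanishes on a $C^{1,\mathrm{Dini}}$ portion of the boundary is $C^1$ up to that portion \cite{W}.

We set
\[
\rho=Q^{-2/3},\qquad\text{and on }\p\W,\qquad q=\frac{|Du|^2}{Q^2}=\rho^3|Du|^2,\qquad d=\dist(\cdot,K).
\]
From now on $c$ and $C$ depend only on $K$, and $c_M$, $C_M$ may also depend on a parameter $M\ge1$. None of them depends on $Q$ or on the modulus of continuity in \eqref{H}. We always take $\rho$ small in terms of these constants.

For $X\in\p\W$, the function $u\le1$ is subharmonic in $B_{d(X)}(X)$ and vanishes on half of this ball. Thus $|Du|\le C/d$ on $\p\W$, that is,
\begin{equation}\label{eq:qd}
q\le C\rho^3/d^2.
\end{equation}

\subsection{Balance of forces}

Fix any orthonormal coordinates. Let $\W'\subset\R^2$ be the projection of $\W$, and let $g:\W'\to\R$ describe its lower boundary. Since $\p\W$ is $C^1$, $|Dg|\to\infty$ at $\p\W'$. We regard $q$ and $d$ as functions of $x\in\W'$.

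The \emph{face} through $x$ is
\[
G(x)=\{g=P_x\}=\{Dg=Dg(x)\},
\]
and its \emph{slope} is $|Dg(x)|$. Faces are compact and convex, and distinct faces are disjoint. Their extreme points lift to extreme points of $\overline\W$.

\begin{lemma}\label{lem:balance}
Let $S\subset\R^2$ be a bounded Borel set and $U=(Dg)^{-1}(S)$. For every affine function $\ell$,
\[
\int_Uq\,\ell\,dx=\int_U\ell\,dx.
\]
\end{lemma}

\begin{proof}
It suffices to show that $\int(q-1)\phi=0$ for $\phi=\chi(Dg)\ell$ with $\chi\in C_c(\R^2)$. For $t>0$ consider the convex function
\[
g_t(x)=\sup_{\xi\in\W'}\big[P_\xi(x)+t\chi(Dg(\xi))\ell(x)\big].
\]
Let $Z\subset\W'$ be a compact neighborhood of $Z_0=(Dg)^{-1}(\supp\chi)$. By compactness, $g(x)-P_\xi(x)$ has a positive lower bound for $\xi\in Z_0$ and $x\notin Z$. So $g_t=g$ outside $Z$ when $t$ is small.

Taking $\xi=x$ gives $g_t\ge g+t\phi$. Only points with $P_\xi(x)\ge g(x)-O(t)$ matter in the supremum. By \eqref{eq:subgrad}, it follows that $(g_t-g)/t\to\phi$ uniformly. Replacing $g$ by $g_t$ therefore gives an admissible set $\W_t$.

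Choose $\psi\in C_c^\infty(\W')$ with $\psi\ge\phi$ everywhere and $\psi>\phi$ on $Z$. For small $t$, the set $\W_t$ contains the domain with lower boundary $g+t\psi$. That domain is the image of $\W$ under a smooth vertical deformation supported away from $K$. Transporting $u$ by this deformation changes its Dirichlet integral by $t\int|Du|^2\psi\,dx+o(t)$, with $Du$ evaluated on the graph. This is Hadamard's formula, and \eqref{H} justifies the integration by parts. Hence
\[
0\le J(\W_t)-J(\W)\le tQ^2\int(q\psi-\phi)\,dx+o(t).
\]
Let $t\to0$ and then $\psi\to\phi$. Finally replace $\chi$ by $-\chi$.
\end{proof}

\begin{corollary}\label{cor:face}
We have $q=1$ at every extreme point of $\overline\W$. Moreover, for $x\in\W'$ and $0<t<1$,
\begin{equation}\label{eq:star}
t^2\min_{(1-t)x+tG(x)}q\le1.
\end{equation}
\end{corollary}

\begin{proof}
The open set $U_\eta=\{\xi:P_\xi(x)>g(x)-\eta\}$ is a union of faces. It is star-shaped about $x$, because $P_\xi(x)$ is nonincreasing as $\xi$ moves along a ray from $x$. By \eqref{eq:subgrad} it shrinks to $G(x)$ as $\eta\to0$. Lemma \ref{lem:balance} gives
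\[
|U_\eta|=\int_{U_\eta}q\ge t^2|U_\eta|\inf_{(1-t)x+tU_\eta}q,
\]
and \eqref{eq:star} follows from the continuity of $q$. If $G(x)=\{x\}$, the equality gives $q(x)=1$. The coordinates were arbitrary, so $q=1$ at all exposed points, and hence at all extreme points.
\end{proof}

\subsection{The flat face}

By \eqref{eq:qd} and Corollary \ref{cor:face}, extreme points satisfy $d\le C\rho^{3/2}$. Therefore
\[
\conv K\subset\W\subset\conv K+B_{C\rho^{3/2}}.
\]
After a fixed dilation, the three contact points of the tritangent plane have mutual distances at least $2$. Take this plane to be $\{x_3=0\}$, with $K$ above it. Then $|g|\le C\rho^{3/2}$ on the triangle spanned by the contact points, so $|Dg|\le C\rho^{3/2}$ at its centroid. We move the coordinates by $O(\rho^{3/2})$ so that the tangent plane of $\p\W$ there becomes $\{x_3=0\}$. Now $g\ge0$, and
\[
F=\{g=0\}
\]
is a face.

In these coordinates, $\p K\cap\{x_3<c\}$ is contained in the graphs of three functions $k_i$ over discs $B'_{r_0/2}(c_i)$. They are defined in $B'_{r_0}(c_i)$, where $r_0$ depends only on $K$, and they satisfy
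\[
g<k_i,\qquad c\le D^2k_i\le C,\qquad Dk_i(c_i)=0,\qquad 0<k_i(c_i)\le C\rho^{3/2}.
\]
Let $T$ be the triangle with vertices $c_1,c_2,c_3$, and let $\delta(x)=\min_i|x-c_i|$. By convexity, $0\le g\le C\rho^{3/2}+C\dist(\cdot,T)^2$ within distance $r_0$ of $T$. Hence
\begin{equation}\label{eq:slope}
|Dg(x)|\le C\big(\rho^{3/4}+\dist(x,T)\big)\qquad\text{if }\dist(x,T)<r_0/3.
\end{equation}

We also claim that
\begin{equation}\label{eq:locate}
\delta(x)\le C\big(|Dg(x)|+\sqrt{d(x)}\big)\qquad\text{in }\W'.
\end{equation}
We may assume that the right-hand side is small. Since $P_x\le0$ on $F$, we have $g(x)\le C|Dg(x)|$. The point of $K$ nearest to $(x,g(x))$ then has small height, so it has the form $(\xi,k_i(\xi))$. The function $k_i-P_x$ is nonnegative, has bounded Hessian, and is at most $2d(x)$ at $\xi$. Thus $|Dk_i(\xi)-Dg(x)|\le C\sqrt{d(x)}$. The uniform convexity of $k_i$ gives \eqref{eq:locate}.

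In particular,
\begin{alignat}{2}
\delta&\le C(|Dg|+\rho^{3/4})\qquad&&\text{at the extreme points of any face},\label{eq:ext}\\
q&\le C\rho^3/\delta^4&&\text{where }\delta\ge C|Dg|.\label{eq:tail}
\end{alignat}

Set
\[
\e=\rho^{1/2},\qquad N_i=B'_\e(c_i),\qquad\cD(x)=\int_0^{d(x)}\theta_x(r)\frac{dr}r\quad\text{for }x\in N_i.
\]
In $N_i$ we have $d\le C\e^2$, and $g$ and $k_i$ have slope $O(\e)$ in $B'_{2\e}(c_i)$. At scale $d(x)$, the set $\W\setminus K$ is therefore close to a slab of width $d(x)$, and $u$ is comparable to $1$ in the middle of the slab. Lemma \ref{lem:hopf} yields
\begin{equation}\label{eq:hopf}
ce^{-C\cD}\le\frac{d^2q}{\rho^3}\le Ce^{-c\cD}\qquad\text{in }N_i.
\end{equation}

By \eqref{eq:ext}, the extreme points of $F$ lie within $C\rho^{3/4}$ of the vertices of $T$. All three vertices occur, because $F$ contains a point close to the centroid. So $\p F$ contains three long edges, one close to each side of $T$.

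We work with the edge $E$ close to $[c_1,c_2]$. Everything below holds after permuting the indices. Let $y$ be the signed distance to the line of $E$, with $F\subset\{y\le0\}$. Let $s$ be the affine coordinate along this line with $s(c_1)=0$ and $s(c_2)=1$. Put $I=[2\e,1-2\e]$. Then $|s|\le\e$ in $N_1$, $|s-1|\le\e$ in $N_2$, and $E\supset[\e,1-\e]\times\{0\}$.

We say that a face \emph{joins $N_1$ to $N_2$} if its extreme points lie in $N_1\cup N_2$ and both discs contain one. Over $I$, such a face is the region between two affine graphs, which may coincide. We call them its \emph{lower} and \emph{upper sides}, and note that their lines support the face. The face is disjoint from $F$, so over $I$ it lies in $\{y>0\}$. By the upper side of $F$ we mean $E$. Finally,
\begin{equation}\label{eq:join}
\text{if }x=(s,y),\ s\in I,\ 0<y\le\rho^{2/3},\text{ then $G(x)$ joins $N_1$ to $N_2$.}
\end{equation}
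Indeed, by \eqref{eq:slope} and \eqref{eq:ext} the extreme points of $G(x)$ lie in $N_1\cup N_2\cup N_3$. None is in $N_3$, since a segment from $x$ to $N_3$ crosses $E$. Both $N_1$ and $N_2$ occur because $s\in I$.

\subsection{Long faces}

The next lemma says that a strip of long faces must be held up at each end by a force proportional to its width.

\begin{lemma}\label{lem:strip}
Let $G_0$ be $F$ or a face joining $N_1$ to $N_2$. Let $G_1$ be another face joining $N_1$ to $N_2$ that lies above $G_0$ over $I$. Assume that both have slope at most $\rho^{3/4}$. Let $y=Y_0(s)$ be the upper side of $G_0$ and $y=Y_1(s)$ the lower side of $G_1$. Put $W=(Y_1-Y_0)(1/2)$, and let $U$ be the union of the faces that meet
\[
\Sigma=\{s\in I,\ Y_0(s)<y<Y_1(s)\}.
\]
Then
\begin{gather}
U\subset\{-\e\le s\le1+\e,\ \ Y_0(s)-C\e W\le y\le Y_1(s)+C\e W\},\label{eq:width}\\
\int_{U\cap\{s<3/4\}}q\,dx\ge cW.\label{eq:force}
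\end{gather}
\end{lemma}

\begin{proof}
The affine function $Y_1-Y_0$ is positive on $I$, so it is at most $2W$ there. By \eqref{eq:ext}, $Y_1\le C\rho^{3/4}$ on $I$. By \eqref{eq:join}, each face in $U$ joins $N_1$ to $N_2$. It is disjoint from $G_0$ and $G_1$, so its part over $I$ lies in $\Sigma$. Hence $U\cap\{s\in I\}=\Sigma$.

A point of $U$ with $s\notin I$ lies on a segment, contained in its face, that crosses all of $I$. Along this segment $y-Y_0(s)$ is affine, and over $I$ it lies between $0$ and $Y_1-Y_0$. Extrapolating over a distance at most $3\e$ gives \eqref{eq:width}.

Apply Lemma \ref{lem:balance} with $S=Dg(\Sigma)$ and $\ell=3/4-s$. The function $Y_1-Y_0$ is a nonnegative combination of $s-2\e$ and $1-2\e-s$, and
\[
\int_0^1(3/4-s)s\,ds=\frac1{24},\qquad\int_0^1(3/4-s)(1-s)\,ds=\frac5{24}.
\]
Also $|U\setminus\Sigma|\le C\e W$ by \eqref{eq:width}. Thus $\int_Uq\ell=\int_U\ell\ge cW$, which implies \eqref{eq:force}.
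\end{proof}

\begin{lemma}\label{lem:peak}
Let $G_0$ be $F$, or a face joining $N_1$ to $N_2$ with slope at most $M\rho$. Let $E_0$ be the intersection of $G_0$ with the line of its upper side. Then $E_0$ contains a point $z$ with
\[
|z-c_1|\le C_M\rho,\qquad q(z)\ge c_M/\rho.
\]
\end{lemma}

\begin{proof}
Let $y_j$ decrease strictly to $Y_0(1/2)$. For large $j$, apply Lemma \ref{lem:strip} with $G_1$ the face through $(1/2,y_j)$. We obtain sets $U_j$ and widths $W_j\to0$. Every face in $U_j$ crosses $\{s=1/2\}$ between $Y_0(1/2)$ and $y_j$. So the gradients on $U_j$ converge uniformly to the gradient on $G_0$. Together with \eqref{eq:width}, this shows that all accumulation points of the $U_j$ lie in $E_0$.

The slices $U_j\cap\{s=\mathrm{const}\}$ have length at most $CW_j$. Divide \eqref{eq:force} by $W_j$ and use the continuity of $q$:
\[
\int_{E_0\cap\{s\le3/4\}}q\,ds\ge c.
\]
On this segment $\delta(x)\ge c|x-c_1|$. If $A\ge CM$, then by \eqref{eq:tail} the part outside $B'_{A\rho}(c_1)$ contributes at most $CA^{-3}$. Fix $A$ large. The part inside has length at most $2A\rho$ and contributes at least $c/2$, which gives $z$.
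\end{proof}

Take $G_0=F$. By \eqref{eq:qd}, $k_1(c_1)\le d(z)\le C\rho^2$. This improves our bounds near the vertices to
\begin{equation}\label{eq:core}
g(x)+d(x)\le C(\rho+|x-c_i|)^2,\qquad|Dg(x)|\le C(\rho+|x-c_i|)\qquad\text{in }B'_{r_0/3}(c_i).
\end{equation}
Outside the flat face there is a matching lower bound for $d$.

\begin{lemma}\label{lem:gap}
If $x$ is not an interior point of $F$ and $|Dg(x)|\le M\rho$, then $d(x)\ge c_M\rho^2$. Consequently
\begin{equation}\label{eq:qup}
q\le C_M\frac{\rho^3}{(\rho+\delta)^4}\qquad\text{in }U_M:=\{0<|Dg|\le M\rho\}.
\end{equation}
\end{lemma}

\begin{proof}
We first bound the area of $U_M$. A face in $U_M$ cannot have extreme points in all three discs, because it would then contain the centroid of $T$, which belongs to $F$. So it either lies in one disc or joins two of them, say $N_1$ and $N_2$. In the second case, Lemma \ref{lem:peak} shows that the line of its upper side and the line of $E$ both pass within $C_M\rho$ of $c_1$ and of $c_2$. Over $I$ the face therefore lies in $\{0<y\le C_M\rho\}$. The rest of it is within $C\e$ of $c_1$ or $c_2$. Since $\e^2=\rho$, Lemma \ref{lem:balance} gives
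\begin{equation}\label{eq:area}
\int_{U_M}q=|U_M|\le C_M\rho.
\end{equation}

Now let $d(x)=\tau^2$. We may assume $\tau\le\rho$. By \eqref{eq:locate}, $|x-c_i|\le C_M\rho$ for some $i$. The function $k_i-P_x$ is nonnegative, has bounded Hessian, and is at most $2\tau^2$ at $x$. So it is at most $C\tau^2$ in $B'_{4\tau}(x)$. In that disc $d\le C\tau^2$ and $0\le g-P_x\le C\tau^2$. It follows that $|Dg|\le(M+C)\rho$ in $B'_\tau(x)$. As $F$ is convex, at least half of $B'_\tau(x)$ belongs to $U_{M+C}$.

Take a cutoff $\varphi\ge0$ supported in $B'_{2\tau}(x)$, equal to $1$ in $B'_\tau(x)$, with $|D^2\varphi|\le C\tau^{-2}$. For $r\le\tau$, we use \eqref{eq:mean} and move the averaging onto $\varphi$:
\[
\int_{B'_\tau(x)}r\theta_\xi(r)\,d\xi\le C\int(g-P_x)(\xi)\Big(\fint_{\p B'_{2r}(\xi)}\varphi-\varphi(\xi)\Big)d\xi\le Cr^2\tau^2.
\]
Hence the average of $\cD$ over $B'_\tau(x)$ is at most $C\tau^2$, and $\cD\le1$ on three quarters of this disc. By \eqref{eq:hopf}, $q\ge c\rho^3\tau^{-4}$ on a subset of $U_{M+C}$ of area $c\tau^2$. Now \eqref{eq:area} gives $\rho^3\tau^{-2}\le C_M\rho$, which is the first claim.

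Estimate \eqref{eq:qup} follows from \eqref{eq:qd} where $\delta\le CM\rho$, and from \eqref{eq:tail} elsewhere.
\end{proof}

\subsection{Comparison at a corner}

Let $E'$ be the edge of $F$ close to $[c_1,c_3]$, and let $y'$ be the signed distance to its line. The face $F$ lies in the sector
\[
V=\{y\le0\}\cap\{y'\le0\}.
\]
Call its vertex $x_0$. Let $z\in E$ and $z'\in E'$ be the points near $c_1$ given by Lemma \ref{lem:peak} for $G_0=F$ and $M=1$. The two lines meet at an angle bounded away from $0$ and $\pi$. So we can fix $R=C\rho$, with $R\ge\rho$, such that
\[
x_0,\ z,\ z'\in B'_{R/4}(c_1).
\]
By \eqref{eq:core}, $|Dg|\le M\rho$ in $B'_{2R}(c_1)$ for some $M$ depending only on $K$. We fix this $M$ and drop it from the constants.

We have $q(z)\ge c/\rho$, and $d(z)\ge c\rho^2$ by Lemma \ref{lem:gap}. The upper bound in \eqref{eq:hopf} then gives $\cD(z)\le C$. Also $\theta_z(r)\le C(\rho+r)$ by \eqref{eq:core}. Hence
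\[
\int_0^{r_0/4}\theta_z(r)\frac{dr}r\le C+C\rho|\log\rho|\le C,
\]
and the same holds for $z'$. Let $\theta(r)=\theta_z(r)+\theta_{z'}(r)+r$ for $r\le r_0/4$, extended as a constant for larger $r$. Define
\[
\omega(t)=t\int_t^\infty\theta(r)\frac{dr}{r^2}.
\]
Since $\theta$ is nondecreasing, $\omega$ is concave and nondecreasing, and $\omega\ge\theta$. Moreover $\omega(0^+)=0$, and Fubini's theorem gives
\begin{equation}\label{eq:dini}
\int_0^1\omega(t)\frac{dt}t\le C.
\end{equation}
Apply \eqref{eq:homothety} to $z$ and the far end of $E$. We obtain
\begin{equation}\label{eq:edge}
g(s,y)\le y\,\theta_z(3y)\le3y\,\omega(y)\qquad\text{for }s(z)\le s\le1/2,\quad 0\le y\le r_0/12.
\end{equation}

This bound does not reach the corner. We now extend it there along the long faces, by showing that they cannot focus. In the language of \eqref{SP}, this is the estimate for the obstacle.

\begin{lemma}\label{lem:obstacle}
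If $x\in B'_{2R}(c_1)$ and $G(x)$ joins $N_1$ to $N_2$, then $y=y(x)$ is positive and $g(x)\le Cy\,\omega(y)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:strip} with $G_0=F$ and $G_1=G(x)$. Then $Y_0=0$ and $W=Y_1(1/2)$.

Let $P$ be the tangent plane along $G_1$, or along a face in $U$, and put $p=\p_yP$. Since $\p_yg$ is nondecreasing on $\{s=1/2\}$, we have $0\le p\le M\rho$. We know that $P\le0$ on $E$. We also know that $P\ge0$ on its own face, which for each $s\in I$ contains a point with $0<y\le2W$. Therefore
\begin{equation}\label{eq:plane}
-2Wp\le P(s,0)\le0\qquad\text{for }s\in I.
\end{equation}
In particular $|\p_sP|\le CWp$, and so $U\subset U_{2M}$.

By \eqref{eq:width}, the slice of $U$ at $s$ has length at most $Y_1(0)_++C(\e+|s|)W$. On $U\cap\{s<3/4\}$ we have $\delta\ge c|s|$. Combining \eqref{eq:force} and \eqref{eq:qup},
\[
cW\le C\int_\R\big(Y_1(0)_++(\e+|s|)W\big)\frac{\rho^3}{(\rho+|s|)^4}\,ds\le C\big(Y_1(0)_++\e W\big).
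\]
Thus $Y_1(0)\ge cW$. Since $|Y_1'|\le CW$ and $|s(x)|\le\e$, it follows that
\[
y(x)\ge Y_1(s(x))\ge cW.
\]

Now take $P=P_x$. By convexity and \eqref{eq:edge},
\[
p=\p_yg(1/2,W)\le\frac{g(1/2,2W)}W\le C\omega(W).
\]
Extrapolating \eqref{eq:plane} gives $P(s(x),0)\le Wp$. Hence $g(x)=P(x)\le p(y+W)\le Cy\,\omega(y)$.
\end{proof}

The last ingredient is the complementarity condition: where the slope of $u$ is much larger than $Q$, the free boundary lies on the obstacle. It plays the role of the lemma in \cite[Section 3]{CS} on points with $|Du|>Q$.

\begin{lemma}\label{lem:contact}
Given $A$, the following holds for $\rho$ small. If $x\in B'_{2R}(c_1)$ and $\theta_x(r)\le A\omega(r)$ for $r\le\rho$, then $G(x)$ is $F$, or it joins $N_1$ to $N_2$, or it joins $N_1$ to $N_3$.
\end{lemma}

\begin{proof}
Otherwise all extreme points of $G(x)$ lie in $N_1$. By \eqref{eq:ext}, $G(x)$ then has diameter at most $C\rho^{3/4}$. Take $t=\rho^{1/4}$. The set $(1-t)x+tG(x)$ lies in $B'_{C\rho}(c_1)$, so on it $d\le C\rho^2$ by \eqref{eq:core}. On the same set $\cD\le CA$, by \eqref{eq:homothety} and \eqref{eq:dini}. So \eqref{eq:hopf} gives $q\ge c(A)/\rho$ there. Then \eqref{eq:star} yields $c(A)\rho^{-1/2}\le1$, which is false for small $\rho$.
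\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Assume \eqref{H}. We use the barrier
\[
\Psi=C_0\big(b(y)+b(y')\big),\qquad b(t)=\int_0^{t_+}\omega.
\]
It vanishes on $V$. Since $\omega$ is concave, $b(t)\ge t\omega(t)/2$ for $t\ge0$, and $D\Psi$ has modulus of continuity $2C_0\omega$. We claim that, for $C_0$ large depending only on $K$,
\begin{equation}\label{eq:barrier}
g\le\Psi\qquad\text{in }B'_{2R}(c_1).
\end{equation}

First let $R\le|x-c_1|\le2R$. There are three cases.
\begin{itemize}
\item If $x\in V$, then $x$ is outside the triangle with vertices $x_0,z,z'$. So it belongs to the convex hull of $E\cup E'$, and $g(x)=0$.
\item If $0<\dist(x,V)\le R/2$, the nearest point of $V$ lies on $E$ beyond $z$, or on $E'$ beyond $z'$. Then \eqref{eq:edge}, or its analogue for $E'$, gives $g(x)\le\Psi(x)$.
\item If $\dist(x,V)>R/2$, then $\max\{y,y'\}\ge cR$. Since $\omega(t)\ge t$ for $t\le r_0/4$, we get $\Psi(x)\ge cC_0R^2$. On the other hand $g(x)\le CR^2$ by \eqref{eq:core}.
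\end{itemize}

Suppose now that \eqref{eq:barrier} fails. Then $g-\Psi$ attains a positive maximum over $B'_{2R}(c_1)$ at some $x\in B'_R(c_1)$. At this point $\theta_x(r)\le2C_0\omega(r)$ for $r\le R$. By Lemma \ref{lem:contact}, $x$ lies on $F$, or on a face joining $N_1$ to another disc. In the first case $g(x)=0$. In the second, Lemma \ref{lem:obstacle} or its analogue for $E'$ gives $g(x)\le\Psi(x)$. Both are contradictions, so \eqref{eq:barrier} holds.

It follows that $g(x_0)=0$. Since $F\subset V$, the vertex $x_0$ is an extreme point of $F$, and Corollary \ref{cor:face} gives
\[
q(x_0)=1.
\]
But \eqref{eq:barrier} also gives $\theta_{x_0}(r)\le2C_0\omega(r)$ for $r\le R$, so $\cD(x_0)\le C$. By \eqref{eq:hopf} and \eqref{eq:core},
\[
q(x_0)\ge\frac{c\rho^3}{d(x_0)^2}\ge\frac c\rho.
\]
This is impossible when $\rho$ is small. Hence \eqref{H} fails for all large $Q$.
\end{proof}

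\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem \ref{thm:high}]
The case $n=3$ is contained in Theorem \ref{thm:sing}. For $n\ge4$ write $X=(x,X'')\in\R^2\times\R^{n-2}$, with the centers of the balls in the plane $\Pi=\{X''=0\}$. Schwarz symmetrization in $X''$ fixes $K$ and preserves volume. It preserves convexity by the Brunn--Minkowski inequality, and it does not increase the Dirichlet integral \cite{BS}. So there is a minimizer $\W$ that is invariant under orthogonal transformations of $X''$.

Its boundary can touch $K$ only on $\Pi$. A contact point outside $\Pi$ would generate an $(n-3)$-dimensional sphere of contact points, and the integral in Section \ref{ss:ex} would diverge in the two transversal directions.

Assume that $\p\W$ is $C^{1,\mathrm{Dini}}$. Then $Du$ is continuous up to $\p\W\setminus K$. Let $\W^\flat$ and $K^\flat$ be the sections by a three-dimensional space containing $\Pi$. The set $K^\flat$ has a nondegenerate tritangent plane parallel to $\Pi$. We restrict $q$ and $d$ to $\p\W^\flat$. The proof of Theorem \ref{thm:sing} used $u$ and minimality only through the continuity of $q$ and the four facts below, which we check for $\W^\flat$.

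\emph{The bound \eqref{eq:qd}.} Its proof holds in any dimension.

\emph{Extreme points.} The proof of Lemma \ref{lem:balance} holds in any dimension, provided the perturbed faces stay away from $K$. As in Corollary \ref{cor:face}, $q=1$ at the extreme points of $\overline\W$ outside $K$. By symmetry, the extreme points of $\overline{\W^\flat}$ are extreme points of $\overline\W$. So they all satisfy $d\le C\rho^{3/2}$, and $q=1$ at those outside $\Pi$.

\emph{Balance of forces.} The faces of $\W^\flat$ with slope at most $1$ stay away from $\Pi$. Perturb them as in Lemma \ref{lem:balance} and rotate the perturbation about $\Pi$. This gives admissible convex sets in $\R^n$. We obtain Lemma \ref{lem:balance} for $S\subset B'_{1/2}$, with $dx$ replaced by $|X''|^{n-3}dx$. All faces to which the lemma was applied after the choice of $F$ have slope $O(\rho^{2/3})$. On them this weight equals a fixed constant times $1+o(1)$ as $\rho\to0$. Hence \eqref{eq:star} on these faces, \eqref{eq:force}, and the upper bound in \eqref{eq:area} remain valid with different constants.

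\emph{The estimate \eqref{eq:hopf}.} Near a point over $N_i$, the boundary $\p\W$ is the graph of a convex function $\tilde g(x,\xi)$, where $\xi\in\R^{n-3}$ denotes the remaining coordinates. By rotational symmetry, $0\le\tilde g(x,\xi)-g(x)\le C|\xi|^2$. So the function $\theta$ of $\tilde g$ at $(x,0)$ lies between $\theta_x(r)$ and $\theta_x(r)+Cr$. Lemma \ref{lem:hopf} in $\R^n$ then gives \eqref{eq:hopf}.

We therefore reach the same contradiction for large $Q$.
\end{proof}

\end{document}
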